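\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\swapnumbers
\newtheoremstyle{slanted}{}{}{\itshape}{}{\scshape}{:}{.5em}{}
\newtheoremstyle{upright}{}{}{\normalfont}{}{\scshape}{:}{.5em}{}
\theoremstyle{slanted}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{upright}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate,1]{label=\textup{(\roman*)}}
\setlist[enumerate,2]{label=\textup{(\alph*)}}
\begin{document}

\title[The Jewett--Krieger theorem on manifolds]{Constructing minimal homeomorphisms from wandering trees and the Jewett--Krieger theorem on manifolds}
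\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Jewett--Krieger theorem on manifolds. Every ergodic automorphism of a non-atomic Lebesgue space is isomorphic to a minimal, uniquely ergodic, volume-preserving homeomorphism of the two-torus. The same holds on any closed connected manifold of dimension at least three on which the circle acts smoothly without fixed points, such as the three-sphere. More generally, any aperiodic homeomorphism of a zero-dimensional compact metric space has a minimal model, with the same invariant measures, on each of these manifolds. The construction rests on trees which are disjoint from their iterates. Thin neighbourhoods of such trees let us prescribe finitely many orbits of a periodic map while keeping control of all the others.
\end{abstract}

\maketitle

\section{Introduction}

Ergodic theory and topological dynamics look at a transformation in two different ways, and it is an old problem to decide how far one view constrains the other. The link is tightest for a homeomorphism which is \emph{strictly ergodic}, that is, minimal and with only one invariant probability measure. One might expect such a map to have special ergodic properties. Robert Jewett and Wolfgang Krieger showed that it need not: every ergodic automorphism of a non-atomic Lebesgue space is isomorphic to a strictly ergodic homeomorphism of the Cantor set \cite{Jew,Kri}. Tomasz Downarowicz later treated many measures at once, by giving a minimal model for every aperiodic zero-dimensional system \cite{Dow06}.

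These models are built by coding, and their phase spaces are totally disconnected. On manifolds, there are general theorems if strict ergodicity is not required. Douglas Lind and Jean-Paul Thouvenot realised all ergodic systems of finite entropy by area-preserving homeomorphisms of the torus \cite{LT}, and Nishant Chandgotia and Tom Meyerovitch obtained models on manifolds with no restriction on entropy \cite{CM}. Those constructions place the given measure inside a system which has many others. This leaves the following question.

\begin{question}\label{question}
Is every ergodic automorphism of a non-atomic Lebesgue space isomorphic to a strictly ergodic homeomorphism of a closed manifold?
\end{question}

The closest earlier work is that of Fran\c{c}ois B\'eguin, Sylvain Crovisier and Fr\'ed\'eric Le~Roux \cite{BCL}, who raise the realisation problem on manifolds and answer it in part. Refining a construction of Mary Rees \cite{Rees}, they show that if a system has a strictly ergodic model on a manifold of dimension at least two, then so do its ergodic extensions. In particular, every ergodic system with an irrational rotation as a factor has such a model on the torus. Their method needs a factor which has been realised already. The other main source of examples is the approximation by conjugation method of Anosov and Katok \cite{AK,FK}. With it, Albert Fathi and Michael Herman produced strictly ergodic diffeomorphisms on manifolds with a locally free circle action \cite{FH}, and Alistair Windsor produced minimal ones with prescribed numbers of ergodic measures \cite{Win}. The systems obtained in this way have a special structure; see \cite{FW}.

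Here we answer Question~\ref{question} affirmatively. The manifold may be fixed in advance: it can be the two-torus, or any closed connected manifold of dimension at least three with a smooth circle action without fixed points. We know of no earlier answer on any manifold. Unique ergodicity is not needed for the method. We show that every aperiodic zero-dimensional system becomes isomorphic to a minimal homeomorphism of the given manifold once we discard sets which are null for all invariant measures.

The key idea comes from the construction of minimal homeomorphisms on point-like spaces by Robin Deeley, Ian Putnam and Karen Strung \cite[Section~1]{DPS}. They use general position to find an arc in a sphere which misses its own iterates, and they thicken long runs of these iterates to disjoint thin tubes. Surgery inside the tubes changes the cohomology of the space and leaves the invariant measures as they were. We use the same device for the opposite purpose, keeping the space and changing the measurable dynamics. If a tree misses its iterates, then each iterate of a thin neighbourhood of the tree can be rearranged independently of the others. By sliding points along the branches, we can make an orbit follow a prescribed itinerary. The whole operation is a conjugation, so it creates no uncontrolled recurrence.

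Several further ingredients are borrowed. The passage through periodic maps is that of \cite{AK}, and the averaging in Lemma~\ref{average} follows \cite{FH}. Moving points along thin tubes goes back to Oxtoby and Ulam \cite{OU}. The use of markers, and of codes which change on smaller and smaller sets, is standard in the zero-dimensional theory \cite{Kri82,Dow06}.

Section~\ref{trees} provides the trees. In Section~\ref{construct} we build a sequence of periodic maps, each of which stores all the words of a certain length as its orbits, and we pass to the limit. The main theorem and its consequences are in Section~\ref{models}. Section~\ref{outlook} lists some questions which the method does not settle.

\section{Wandering trees}\label{trees}

Throughout, $M$ is one of the following:
\begin{itemize}
\item the torus $\T^2=\R^2/\Z^2$, with $\R/\Z$ acting by translation in the first coordinate;
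\item a closed connected smooth manifold of dimension at least three, with a smooth action of $\R/\Z$ without fixed points.
\end{itemize}
We fix a compatible metric $d$ on $M$. By a \emph{circle action} we always mean an action smoothly conjugate to the given one. Its isotropy groups are finite and of bounded order.

A \emph{rotation of order $q$} is a map $f=\rho_{p/q}$, where $\rho$ is a circle action, $q$ is a prime exceeding the orders of the isotropy groups, and $q\nmid p$. Such a map generates a free action of $\Z/q\Z$, so $M\to M/\langle f\rangle$ is a covering of closed manifolds. An isotopy of the quotient starting at the identity lifts to an isotopy of $M$ through diffeomorphisms commuting with $f$.

We call $Y\subset M$ \emph{wandering} for $f$ if $Y,f(Y),\dots,f^{q-1}(Y)$ are pairwise disjoint. A compact wandering set has a wandering open neighbourhood. We often use the fact that any point of a connected open set can be moved to any other by a diffeomorphism with compact support in that set.

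\begin{lemma}\label{average}
Let $f=\rho_a$ be a rotation, $G$ a non-empty open $f$-invariant set, and $\eta>0$. There is a circle action $\rho'$ with $\rho'_a=f$ such that every orbit of $\rho'$ spends a proportion greater than $1-\eta$ of its time in $G$.
\end{lemma}

\begin{proof}
The generator of $\rho$ descends to a nowhere vanishing vector field on $Q=M/\langle f\rangle$. By Thurston's jiggling lemma \cite[Section~5]{Thu}, $Q$ has a smooth triangulation whose simplices of codimension one are everywhere transverse to this field. Each orbit therefore meets their union $S$ in a finite set. The proportion of time which the orbit of a point spends in the closed $\delta$-neighbourhood of $S$ is upper semicontinuous in the point, and it decreases to zero with $\delta$. By Dini's theorem, it is everywhere less than $\eta$ for some $\delta$.

The complement of that neighbourhood lies in finitely many disjoint smooth closed balls, one inside each top-dimensional simplex. Since $Q$ is connected and $\dim Q\geq2$, an isotopy carries all these balls into the image of $G$. Lift it to obtain a diffeomorphism $h$ commuting with $f$, and put $\rho'=h\rho h^{-1}$.
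\end{proof}

\begin{definition}\label{admissible}
Fix an arc $K\subset M$, a non-empty open set $U\subset M$, a number $\eta>0$ and an integer $L\geq1$. A path $\gamma:[0,L]\to M$ is \emph{admissible} if
\begin{enumerate}
\item $\diam\gamma([l-1,l])<\eta$ for $l=1,\dots,L$;
\item $\gamma(l_0)\in U$ for some integer $l_0$;
\item for some integers $l_1\le l_2$, the Hausdorff distance from $\gamma([l_1,l_2])$ to $K$ is less than $\eta$.
\end{enumerate}
\end{definition}

Admissibility is preserved by uniformly small perturbations. The next result plays the role of \cite[Lemma~1.1]{DPS}. It is important that $L$ does not depend on $g$ or $N$.

\begin{proposition}\label{tree}
Let $f=\rho_a$ be a rotation of order $q$, and let $K$ be a smooth arc which is wandering for $f$. Let $U$ and $G$ be non-empty open sets with $f(G)=G$, and let $\eta>0$. There are a circle action $\rho'$ with $\rho'_a=f$ and a positive multiple $L$ of $q$ with the following properties.
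\begin{enumerate}
\item Every orbit of $\rho'$ spends a proportion greater than $1-\eta$ of its time in $G$.
\item Let $g=\rho'_{p'/q'}$ be a rotation and let $N\geq1$. There are a smooth arc $K'$, distinct points $o_1,\dots,o_N\in K'$, and paths $\gamma_{i,t}:[0,L]\to M$ starting at $o_i$, for $1\le i\le N$ and $0\le t<q'$, with images $\Gamma_{i,t}$, such that
\begin{enumerate}
\item each $g^t\circ\gamma_{i,t}$ is admissible;
\item $\Gamma_{i,t}\cap\Gamma_{i,t'}=\{o_i\}$ for $t\neq t'$, and $\Gamma_{i,t}\cap\Gamma_{i',t'}=\emptyset$ for $i\neq i'$;
\item $Y=K'\cup\bigcup_{i,t}\Gamma_{i,t}$ is wandering for $g$;
\item $K'$ and $g^{-1}(K')$ have diameter less than $\eta$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\dim M\geq3$, and take $\rho'$ from Lemma~\ref{average}. The manifold has a finite cover by connected open sets of diameter less than $\eta$, so any two points are joined by a path made of a bounded number of pieces of diameter less than $\eta$. Starting at any point, we may travel to $U$, then to an end of $K$, and then along $K$. Hence, for a large multiple $L$ of $q$, an admissible path starts at every point of $M$.

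Given $g$ and $N$, choose a smooth arc $K'$ short enough to be wandering and to satisfy (d), and choose the points $o_i$ on it. Let $\gamma_{i,t}$ be the image under $g^{-t}$ of an admissible path starting at $g^t(o_i)$. Together with $K'$, these paths define a map of a finite tree into $M/\langle g\rangle$. This manifold has dimension at least three. By general position, a small perturbation of the paths, keeping their initial points, makes the map injective. This gives (b) and (c), and (a) is preserved.

On the torus we replace general position by a foliation. Choose coordinates $(r,s)$ in which $\rho$ translates $r$. In $M/\langle f\rangle$, the image of $K$ is an embedded arc. An isotopy moves this arc, a point of the image of $U$ and a point of the image of $G$ into the circle $s=0$. After the corresponding change of coordinates, which commutes with $f$, the circle $s=0$ in $M$ contains $K$, a point of $U$ and a point $(r_0,0)$ of $G$.

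For small $\delta>0$, choose a smooth function $\theta:\R/\Z\to\R$ with $\theta(s)=s/\delta$ for $|s|\le3\delta$. Put
\[
S(r,s)=(r+\theta(s),s),\qquad \Sigma_r=S(\{r\}\times\R/\Z).
\]
Each curve $\Sigma_r$ winds six times around the strip $|s|\le3\delta$. If $\delta$ is small enough, then each $\Sigma_r$ contains two points of $U$ and two disjoint arcs at Hausdorff distance less than $\eta$ from $K$. We may also assume that $G$ contains the box $|r-r_0|<\alpha$, $|s|\le 3\delta$, for some $0<\alpha<1$. By compactness, the curves $\Sigma_r$ can be cut into a uniformly bounded number of arcs of diameter less than $\eta$. So there is a multiple $L$ of $q$ with the following property: from any point of any $\Sigma_r$, and in either direction, an admissible path runs along $\Sigma_r$ and stops before completing the circuit.

Choose an orientation-preserving diffeomorphism $v$ of $\R/\Z$ which maps a set of measure greater than $1-\eta/2$ into $(-\alpha\delta,\alpha\delta)$. Choose a smooth function $\lambda$ of period $1/q$ with $\lambda(r)=\delta(r_0-r)$ on the interval $I=[r_0,r_0+(1-\eta/2)/q]$; we may assume $\eta<1$. The diffeomorphism
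\[
h(r,s)=S\bigl(r,\;v(s+qr)+\lambda(r)\bigr)
\]
commutes with $f$ and maps $\{r\}\times\R/\Z$ onto $\Sigma_r$. Let $\rho'$ be the conjugate by $h$ of the translation action. If $r\in I$ and $e=v(s+qr)$ satisfies $|e|<\alpha\delta$, then $h(r,s)$ has first coordinate $r_0+e/\delta$ and lies in the box. Since $G$ is invariant under translation by $1/q$, this proves (i).

For (ii), take $K'=h([0,\tau]\times\{0\})$, with $\tau<1/q'$ so small that (d) holds. Take $o_i=h(r_i,0)$ with $0<r_1<\dots<r_N<\tau$. The map $g$ permutes the curves $\Sigma_r$. Hence, for each $i$ and $t$, there is a vertical path from $(r_i,0)$, rising to a height less than one, whose image under $g^t h$ is admissible. Tilt these paths slightly, by a different amount for each $t$, and apply $h$. Then (a) and (b) hold. So does (c), because $Y$ lies in the wandering set $h([0,\tau]\times\R/\Z)$.
\end{proof}

\section{Constructing the system}\label{construct}

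In this section, $T$ is a homeomorphism without periodic points of a non-empty, compact, zero-dimensional metric space $X$. We write $\M(T)$ for its set of invariant Borel probability measures, with the weak$^*$ topology. For a Borel set $E\subset X$ we put $\|E\|=\sup_{\mu\in\M(T)}\mu(E)$.

A clopen set $B\subset X$ is a \emph{$\Lambda$-marker} if every orbit visits it infinitely often in both directions, with gaps at least $\Lambda$ and less than $2\Lambda$. Markers exist for every integer $\Lambda\ge1$ \cite{Kri82}. Indeed, cover $X$ by clopen sets $W_1,\dots,W_m$, each disjoint from its first $\Lambda-1$ iterates. Put $B_1=W_1$ and $B_{i+1}=B_i\cup(W_{i+1}\setminus\bigcup_{|j|<\Lambda}T^jB_i)$, and take $B=B_m$.

\begin{definition}\label{stage}
A \emph{stage} of order $q$ is a triple $(f,K,\sigma)$, where $f$ is a rotation of order $q$, $K$ is a smooth arc which is wandering for $f$, and $\sigma:X\to K$ is locally constant.

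Let $B$ be a $\Lambda$-marker with $\Lambda\geq q$. For $x\in X$, let $j(x)\in\{0,\dots,q-1\}$ be the residue modulo $q$ of the least $n\geq0$ with $T^{-n}x\in B$. The associated \emph{coding} of the stage is the locally constant map
\[
\psi:X\to M,\qquad \psi(x)=f^{j(x)}\sigma(T^{-j(x)}x).
\]
\end{definition}

Thus an orbit of $T$ is cut at its visits to $B$, and each piece is cut into blocks of length $q$, with perhaps one shorter block left over. Along each complete block, $\psi$ runs once through an orbit of $f$. We have
\begin{equation}\label{coding}
\psi(Tx)=f(\psi(x))\ \text{ if } j(Tx)\neq0,\qquad \|\{x\mid j(x)=i\}\|\le 2/q\ \text{ for each } i.
\end{equation}
Moreover, the set of first points of complete blocks has measure at least $1/(2q)$ for every $\mu\in\M(T)$. Both estimates follow by counting along orbits.

At the end of a block, the coding jumps from one point of $K$ to another. Later maps will have to make these jumps. To measure perturbations in a way which ignores them, we use the pseudometric
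\[
d_K(z,z')=\min\{d(z,z'),\,d(z,K)+d(z',K)\}.
\]
It satisfies $d_K\le d\le d_K+\diam K$. For maps, $d$ and $d_K$ denote the corresponding uniform distances. The next lemma says that jumps within a wandering set do not affect averages.

\begin{lemma}\label{robust}
Let $f$ be a rotation of order $q$ and $K$ a compact wandering set. Let $u\in C(M)$, put $\bar u=q^{-1}\sum_{j=0}^{q-1}u\circ f^j$, and let $\eps>0$. There is $\delta>0$ such that every continuous map $F:M\to M$ with $d_K(F,f)\le\delta$ satisfies the following.
\begin{enumerate}
\item $\int u\,d\nu\le\max\bar u+\eps$ for every $F$-invariant probability measure $\nu$.
\item If $F(z)=F(z')$, then $d(z,z')\le\diam f^{-1}(K)+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $c=q^{-1}\sum_{j=0}^{q-1}j\,u\circ f^j$ satisfies $u-\bar u=c\circ f-c$. Since $K$ embeds in $M/\langle f\rangle$, Tietze's theorem gives a continuous $f$-invariant function which agrees with $c$ on $K$. Subtracting it, we may assume that $c$ vanishes on $K$. Then $c$ is uniformly continuous for $d_K$, so $|c\circ f-c\circ F|\le\eps$ when $\delta$ is small. For an $F$-invariant $\nu$,
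\[
\int u\,d\nu=\int\bar u\,d\nu+\int(c\circ f-c\circ F)\,d\nu\le\max\bar u+\eps.
\]
If $F(z)=F(z')$, then $f(z)$ and $f(z')$ are within $2\delta$ of each other, or both are within $2\delta$ of $K$. So (ii) follows from the uniform continuity of $f^{-1}$.
\end{proof}

We come to the inductive step. Parts (ii) and (iii) below will give the isomorphism, part (iv) will give minimality, and part (v) will exclude unwanted invariant measures.

\begin{proposition}\label{step}
Let $(f,K,\sigma)$ be a stage of order $q$. Let $u\in C(M)$ with $|u|\le1$, let $U\subset M$ be non-empty and open, let $\mathcal P$ be a finite clopen partition of $X$, and let $0<\eps<1/2$. There are a coding $\psi$ of this stage, a clopen set $E\subset X$ with $\|E\|<\eps$, and a stage $(f',K',\sigma')$ of order $q'>1/\eps$ such that:
\begin{enumerate}
\item $d_K(f',f)<\eps$, and both $K'$ and $f'^{-1}(K')$ have diameter less than $\eps$;
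\item if $\eps q'\le t\le(1-\eps)q'$ and $T^tx\notin E$, then $d(f'^{\,t}\sigma'(x),\psi(T^tx))<\eps$;
\item if $\sigma'(x)=\sigma'(x')$, then $T^tx$ and $T^tx'$ lie in the same member of $\mathcal P$ for $0\le t<q'$;
\item every orbit of $f'$ which meets $\sigma'(X)$ meets $U$;
\item the average of $u$ over each orbit of $f'$ is less than $\beta+\eps$, where
\[
\beta=\max_{\mu\in\M(T)}\int u\circ\psi\,d\mu .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $d$ by the larger metric $\max_j d(f^j\,\cdot\,,f^j\,\cdot\,)$, we may assume that $f$ is an isometry.

\emph{The constants.} For $\eta>0$, let $\omega$ be the supremum of $|u(z)-u(z')|$ over $d(z,z')\le3\eta$. The same bound then holds for $\bar u$. Fix $\eta$ so small that $11\eta+3\omega<\eps$, and so that $U$ contains the $\eta$-neighbourhood of a non-empty open set $U'$. Apply Proposition~\ref{tree} to $f=\rho_a$, $K$, $U'$, $\eta$ and
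\[
G=\{z\mid\bar u(z)<\min\bar u+\eta\}.
\]
This gives $\rho'$ and $L$. Choose $\Lambda\geq7L/\eta$ and a $\Lambda$-marker $B$. Let $\psi$ be the associated coding and put $E=\bigcup_{|m|\le3L}T^mB$. Then $\|E\|\le7L/\Lambda\le\eta$.

The incomplete blocks occupy a proportion at most $q/\Lambda\le\eta$ of an orbit of $T$. On each complete block, the average of $u\circ\psi$ is at least $\min\bar u$. Hence $\min\bar u\le\beta+2\eta$, and so $\bar u-\beta<3\eta$ on $G$. By Proposition~\ref{tree}(i), the average of the positive part $(\bar u-\beta)_+$ over any orbit of $\rho'$ is at most $5\eta$.

Since $u\circ\psi$ is continuous and limits of empirical measures are invariant, there is a constant $C\geq0$ with
\begin{equation}\label{birkhoff}
\sum_{t=0}^{n-1}\bigl(u(\psi(T^tx))-\beta\bigr)\le\eta n+C\qquad\text{for all }x\in X,\ n\geq1.
\end{equation}
Now choose a rotation $g=\rho'_{p'/q'}$, with $p'/q'$ close to $a$ and $q'$ a large prime, such that
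\begin{equation}\label{close}
d(g^j,f^j)<\eta\ \text{ for } 0\le j\le2\Lambda,\qquad C+16\Lambda<\eta q',
\end{equation}
and such that the average of $(\bar u-\beta)_+$ over every orbit of $g$ is less than $6\eta$. The last condition holds for large $q'$ because these averages are Riemann sums along orbits of $\rho'$.

Partition $X$ into non-empty clopen sets $X_1,\dots,X_N$ so that, for $0\le t<q'$, the following are constant as $x$ ranges over each $X_i$: the point $\sigma(T^tx)$, the member of $\mathcal P$ containing $T^tx$, and whether $T^tx\in B$. Take $K'$, $o_i$, $\gamma_{i,t}$ and $Y$ from Proposition~\ref{tree}(ii), and set $\sigma'=o_i$ on $X_i$. Then (iii) holds. Choose an open set $O\supset Y$ which is wandering for $g$, and pairwise disjoint open sets $O_i\subset O$ with $O_i\supset\bigcup_t\Gamma_{i,t}$.

\emph{The conjugation.} Fix $i$ and $x\in X_i$. Let $t_0<t_1<\dots<t_w$ be the times $t\in[1,q'-1]$ with $T^tx\in B$. Then $t_0\le2\Lambda$ and $t_w\geq q'-2\Lambda$. We call the intervals $[t_k,t_{k+1})$, for $0\le k<w$, the \emph{windows}. We will define diffeomorphisms $H_{i,t}$, for $0\le t<q'$, with compact support in $O_i$. Outside the windows we set $H_{i,t}=\id$.

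Consider the $k$th window, of length $\ell\in[\Lambda,2\Lambda)$. Write $\Gamma_k=\Gamma_{i,t_k}$, and let $V_k\subset O_i$ be an open neighbourhood of $\Gamma_k$, to be specified shortly. The path $\gamma=g^{t_k}\circ\gamma_{i,t_k}$ is admissible; let $l_0,l_1,l_2$ be as in Definition~\ref{admissible}. Choose the following diffeomorphisms, all with compact support in $g^{t_k}(V_k)$.
\begin{itemize}
\item For $1\le l\le L$, a map $\kappa_l$ sending $\gamma(l-1)$ to $\gamma(l)$, whose support has diameter less than $\eta$.
\item For $y\in\sigma(X)$, a map $\lambda_y$ sending $\gamma(l_1)$ to a point within $\eta$ of $y$, whose support lies in the $\eta$-neighbourhood of $K$.
\end{itemize}
These exist because $\gamma([l-1,l])$ and $\gamma([l_1,l_2])$ are connected. Put $A_0=\id$ and $A_l=\kappa_l\cdots\kappa_1$, so that $A_l(\gamma(0))=\gamma(l)$.

Choose integers $l(j)\in[0,L]$ for $0\le j<3L$, changing by at most one at each step, with $l(0)=0$, $l(L)=l_0$ and $l(3L-1)=l_1$. Let $n$ be the largest multiple of $q$ with $n\le\ell-1-L$, so that $n\geq\ell-2L>3L$. Define
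\[
h_j=\begin{cases}
A_{l(j)}, & 0\le j<3L,\\
\lambda_{y(j)}A_{l_1}, & 3L\le j<n,\\
A_{\max\{l_1-(j-n),\,0\}}, & n\le j<\ell,
\end{cases}
\qquad\text{where } y(j)=\sigma\bigl(T^{t_k+q\lfloor j/q\rfloor}x\bigr).
\]
Then $h_0=h_{\ell-1}=\id$. For $0<j<\ell$, one of the following holds:
\begin{equation}\label{ratio}
\begin{aligned}
&h_jh_{j-1}^{-1}\text{ is the identity or some }\kappa_l^{\pm1};\\
&q\mid j,\text{ and }h_jh_{j-1}^{-1}\text{ is supported in the $\eta$-neighbourhood of }K.
\end{aligned}
\end{equation}
Set $H_{i,t_k+j}=g^{-t_k}h_jg^{t_k}$. This map is supported in $V_k$.

We choose the sets $V_k$ in order of increasing $k$, along with open neighbourhoods $M=C_{-1}\supset C_0\supset C_1\supset\cdots$ of $o_i$. We require that
\begin{equation}\label{nested}
\overline{V_k}\cap\Gamma_m\subset C_{k-1}\ \text{ for }m>k,\qquad
V_k\cap\overline{V_{k'}}\subset C_{k'-1}\ \text{ for }k'<k.
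\end{equation}
Any sufficiently thin neighbourhood $V_k$ of $\Gamma_k$ will do. Indeed, $\Gamma_k$ misses the compact set $\Gamma_m\setminus C_{k-1}$, because $\Gamma_k\cap\Gamma_m=\{o_i\}$. It also misses the compact set $\overline{V_{k'}}\setminus C_{k'-1}$, by the first condition at step $k'$. Once the maps in the $k$th window are defined, we take $C_k$ so small that
\begin{equation}\label{core}
d(g^tH_{i,t}z,\;g^tH_{i,t}o_i)<\eta\qquad\text{for } z\in C_k,\ 0\le t<t_{k+1}.
\end{equation}

Do this for every $i$. The sets $g^t(O_i)$ are pairwise disjoint. So there is a diffeomorphism $H$ of $M$ which equals $g^tH_{i,t}g^{-t}$ on $g^t(O_i)$, for all $i$ and $0\le t<q'$, and equals the identity elsewhere. Put
\[
f'=HgH^{-1}.
\]
This is a rotation of order $q'$. Note that $H$ preserves each $g^t(O)$, and that it is the identity on $O$ and on $g^{-1}(O)$, since the times $0$ and $q'-1$ lie in no window. Hence $K'$ is wandering for $f'$, and $f'^{-1}(K')=g^{-1}(K')$. So $(f',K',\sigma')$ is a stage, and the diameters in (i) are less than $\eta$. We also have
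\begin{equation}\label{orbit}
f'^{\,t}(z)=g^tH_{i,t}(z)\qquad\text{for } z\in O_i,\ 0\le t<q'.
\end{equation}

\emph{Proof of} (i). On $g^t(O_i)$, the map $f'g^{-1}$ equals $g^tH_{i,t}H_{i,t-1}^{-1}g^{-t}$, with $t-1$ read modulo $q'$. This is the identity unless $t=t_k+j$ lies in a window with $j>0$, in which case it is $g^jh_jh_{j-1}^{-1}g^{-j}$. By \eqref{close} and \eqref{ratio}, either its support has diameter less than $3\eta$, or its support lies in the $2\eta$-neighbourhood of $K$. In the second case we have used that $f^j=\id$. Thus $d_K(f',g)\le4\eta$, and $d_K(f',f)<5\eta$.

\emph{Proof of} (ii) \emph{and} (iv). Let $x\in X_i$, and let $t=t_k+j$ lie in the $k$th window. By \eqref{orbit}, $f'^{\,t}(o_i)=g^jh_j(\gamma(0))$. If $T^tx\notin E$, then $3L\le j<n$, so $h_j(\gamma(0))$ is within $\eta$ of $y(j)$. Since $f^j(y(j))=\psi(T^tx)$, we obtain
\begin{equation}\label{follow}
d\bigl(f'^{\,t}(o_i),\psi(T^tx)\bigr)<2\eta .
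\end{equation}Every time $t$ in (ii) lies in a window, because $\eps q'>2\Lambda$. This proves (ii). For $j=L$, the point $g^L(\gamma(l_0))$ is within $\eta$ of $\gamma(l_0)\in U'$. This proves (iv).

\emph{Proof of} (v). We first estimate sums along an orbit of $g$. By \eqref{close}, on $q$ consecutive points of such an orbit the sums of $u$ and of $\bar u$ differ by at most $2\omega q$. Let $J\subset[0,q')$ be a disjoint union of intervals of length at least $\Lambda$. Cutting these into intervals of length $q$, we find that
\begin{equation}\label{free}
\sum_{t\in J}\bigl(u(g^tz)-\beta\bigr)\le\sum_{t=0}^{q'-1}(\bar u-\beta)_+(g^tz)+2\omega q'+\frac{2qq'}{\Lambda}\le(7\eta+2\omega)q'
\end{equation}
for every $z\in M$.

Every orbit of $f'$ is the image under $H$ of an orbit of $g$. If the latter misses all the sets $O_i$, then $H$ fixes it pointwise, and \eqref{free} gives the result. Otherwise, our orbit is that of a point $z\in O_i$. Take $x\in X_i$, and let $b\in\{-1,\dots,w-1\}$ be the largest index with $z\in C_b$. There is at most one $k\geq b+2$ with $z\in V_k$. For if $z\in V_k\cap V_m$ with $b+2\le k<m$, then $z\in C_{k-1}$ by \eqref{nested}, contrary to the choice of $b$. We divide the times $0\le t<q'$ into three classes, and bound the sum of $u(f'^{\,t}z)-\beta$ over each.

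The first class is the interval $[t_0,t_{b+1})$. Here $T^tx\in E$ for at most $7Lq'/\Lambda\le\eta q'$ values of $t$. For the other values, $f'^{\,t}z$ is within $3\eta$ of $\psi(T^tx)$, by \eqref{core}, \eqref{orbit} and \eqref{follow}. By \eqref{birkhoff}, the sum is at most $(3\eta+\omega)q'+C$.

The second class consists of the windows with $k>b$ and $z\notin V_k$. Here $f'^{\,t}z=g^tz$, so the sum is at most $(7\eta+2\omega)q'$ by \eqref{free}.

The third class consists of the times outside the windows, together with at most two windows. It has at most $8\Lambda$ elements, and contributes at most $16\Lambda$.

By \eqref{close}, the total is less than $(11\eta+3\omega)q'<\eps q'$.
\end{proof}

We now iterate. Fix a sequence $(u_n)_{n\ge0}$ which runs through a countable dense subset of the unit ball of $C(M,\R)$, taking each value infinitely often. Fix a base $(U_n)_{n\ge0}$ of non-empty open sets of $M$, and clopen partitions $\mathcal P_n$ of $X$ with mesh tending to zero. Begin with any rotation $f_0$, a short smooth arc $K_0$, a constant map $\sigma_0$, and $\eps_0=1/4$.

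Given the stage $(f_n,K_n,\sigma_n)$ of order $q_n$ and the number $\eps_n$, apply Proposition~\ref{step} with $u_n$, $U_n$, $\mathcal P_n$ and $\eps_n$. We obtain a coding $\psi_n$ of this stage, with its function $j_n$, a set $E_n$, a number $\beta_n$, and the next stage. The coding $\psi_n$ takes its values in the finite set $Z_n=\bigcup_jf_n^j(\sigma_n(X))$.

For $n\geq1$, we choose $\eps_n$ after the $n$th stage is known, and so small that:
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item $\eps_n\le\eps_{n-1}/2$ and $\eps_n<1/(40q_n)$;
\item the conclusion of Lemma~\ref{robust} holds for $f_n$, $K_n$, $u_{n-1}$ and $\eps_{n-1}$, with $\delta=4\eps_n$;
\item distinct points of $Z_n$ are more than $4\eps_n$ apart;
\item the closed $2\eps_n$-ball about each point of $Z_n\cap U_{n-1}$ lies in $U_{n-1}$.
\end{enumerate}

\begin{lemma}\label{limit}
The maps $f_n$ converge uniformly to a homeomorphism $f$ of $M$. Every $\nu\in\M(f)$ satisfies $\int u_n\,d\nu\le\beta_n+2\eps_n$ for all $n$.
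\end{lemma}

\begin{proof}
For $m\geq1$ we have $d(f_{m+1},f_m)\le\eps_m+\diam K_m\le\eps_m+\eps_{m-1}$. So the uniform limit $f$ exists, and it is continuous and surjective. Furthermore,
\[
d_{K_n}(f,f_n)\le\eps_n+\sum_{m>n}(\eps_m+\eps_{m-1})\le4\eps_n .
\]
By (C2) and Proposition~\ref{step}(i), the fibres of $f$ have diameter at most $2\eps_{n-1}$ for every $n\geq1$. Hence $f$ is injective. The inequality follows from (C2) and Proposition~\ref{step}(v).
\end{proof}

\begin{lemma}\label{embedding}
There is an invariant Borel set $X_0\subset X$ with $\|X\setminus X_0\|=0$ on which the codings $\psi_n$ converge to a Borel injection $\psi$ satisfying $\psi\circ T=f\circ\psi$. For each $u\in C(M)$, we have $\int u\circ\psi_n\,d\mu\to\int u\circ\psi\,d\mu$ uniformly in $\mu\in\M(T)$. Each measure $\psi_*\mu$ has full support.
\end{lemma}

\begin{proof}
Let $D_n$ be the union of $E_n$ and the set of $x$ for which $j_{n+1}(x)$ lies outside $[\eps_nq_{n+1},(1-\eps_n)q_{n+1}]$. Since $q_{n+1}>1/\eps_n$, at most $4\eps_nq_{n+1}$ residues lie outside this interval. So $\|D_n\|\le9\eps_n$ by \eqref{coding}. If $x\notin D_n$, then Proposition~\ref{step}(ii), applied with $t=j_{n+1}(x)$ to the point $T^{-t}x$, gives $d(\psi_{n+1}(x),\psi_n(x))<\eps_n$.

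Put $D_{\geq n}=\bigcup_{m\geq n}D_m$. Off this set, the limit $\psi(x)=\lim_m\psi_m(x)$ exists, and
\begin{equation}\label{tail}
\|D_{\geq n}\|\le18\eps_n,\qquad d(\psi(x),\psi_n(x))\le2\eps_n\ \text{ for } x\notin D_{\geq n}.
\end{equation}
Let $X_0$ be the set of points whose orbits miss $\bigcap_nD_{\geq n}$. It is Borel and invariant, and it has full measure for every $\mu\in\M(T)$. The uniform convergence of the integrals follows from \eqref{tail}.

Let $x\in X_0$. For large $n$ we have $Tx\notin D_{n-1}$, and so $j_n(Tx)\neq0$. By \eqref{coding}, $\psi_n(Tx)=f_n(\psi_n(x))$. In the limit, $\psi(Tx)=f(\psi(x))$.

Suppose that $x,x'\in X_0$ and $\psi(x)=\psi(x')$. By \eqref{tail} and (C3), $\psi_n(x)=\psi_n(x')$ for all large $n$. As $K_n$ is wandering, $j_n(x)$ and $j_n(x')$ have a common value $j$, and $\sigma_n(T^{-j}x)=\sigma_n(T^{-j}x')$. By Proposition~\ref{step}(iii), $x$ and $x'$ lie in the same member of $\mathcal P_{n-1}$. Hence $x=x'$.

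Finally, let $n\geq1$ and $\mu\in\M(T)$. By Proposition~\ref{step}(iv), $\psi_n$ visits $U_{n-1}$ during each complete block. So $\mu(\psi_n^{-1}(U_{n-1}))\geq1/(2q_n)$. By (C4), \eqref{tail} and (C1),
\[
\psi_*\mu(U_{n-1})\geq\frac1{2q_n}-18\eps_n>0.\qedhere
\]
\end{proof}

\section{Minimal models on manifolds}\label{models}

\begin{theorem}\label{main}
Let $M$ be the two-torus, or a closed connected smooth manifold of dimension at least three which carries a smooth circle action without fixed points. Let $T$ be a homeomorphism without periodic points of a non-empty, compact, zero-dimensional metric space $X$. Then there are a minimal homeomorphism $f$ of $M$, invariant Borel sets $X_0\subset X$ and $M_0\subset M$, and a Borel isomorphism $\psi:X_0\to M_0$ such that:
\begin{enumerate}
\item $\psi\circ T=f\circ\psi$;
\item $X_0$ and $M_0$ have full measure for all invariant probability measures of $T$ and $f$, respectively;
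\item $\psi_*:\M(T)\to\M(f)$ is an affine homeomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $f$, $X_0$ and $\psi$ from Lemmas~\ref{limit} and~\ref{embedding}. By the Lusin--Souslin theorem, $M_0=\psi(X_0)$ is Borel and $\psi:X_0\to M_0$ is a Borel isomorphism. The affine map $\psi_*$ is therefore injective. It is continuous, because $\mu\mapsto\int u\circ\psi\,d\mu$ is a uniform limit of continuous functions for each $u\in C(M)$. So its image is compact and convex.

Let $\nu\in\M(f)$, and let $u$ belong to the dense set from which the $u_n$ were drawn. Applying Lemma~\ref{limit} along the indices $n$ with $u_n=u$, and then Lemma~\ref{embedding}, we get
\[
\int u\,d\nu\le\max_{\mu\in\M(T)}\int u\,d(\psi_*\mu).
\]
By density and scaling, this holds for every real continuous function $u$. The Hahn--Banach theorem now shows that $\nu\in\psi_*(\M(T))$. This proves (iii), and also (ii).

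Every non-empty closed invariant subset of $M$ carries an invariant measure. We have just seen that this measure has the form $\psi_*\mu$, so it has full support by Lemma~\ref{embedding}. Hence $f$ is minimal.
\end{proof}

For the rest of this section, $M$ is as in the theorem. We first answer Question~\ref{question}.

\begin{corollary}\label{JK}
Let $m$ be the normalised volume of a Riemannian metric on $M$. Every ergodic automorphism of a non-atomic Lebesgue probability space is isomorphic to $(M,m,f)$ for some minimal homeomorphism $f$ whose only invariant probability measure is $m$.
\end{corollary}

\begin{proof}
By \cite{Jew,Kri}, the automorphism has a strictly ergodic model on the Cantor set. Theorem~\ref{main} turns this into a strictly ergodic model on $M$. Its measure is non-atomic and has full support. By the homeomorphic measures theorem \cite{OU,Fat}, any two such probability measures on a closed connected manifold are related by a homeomorphism. Conjugating by one, we may assume that the measure is $m$.
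\end{proof}

For example, $\T^2$ and $S^3$ carry strictly ergodic homeomorphisms which are Bernoulli, of any given positive or infinite entropy. They also carry ones isomorphic to the dyadic odometer, or to any non-atomic ergodic system without non-trivial proper factors.

We turn to the case of more than one invariant measure.

\begin{corollary}
Every non-empty metrizable Choquet simplex is affinely homeomorphic to $\M(f)$ for some minimal homeomorphism $f$ of $M$. It is then also the tracial state space of the simple $\mathrm C^*$-algebra $C(M)\rtimes_f\Z$.
\end{corollary}

\begin{proof}
Every such simplex is the set of invariant measures of an infinite minimal subshift \cite{Dow91}, to which we apply Theorem~\ref{main}. Since the resulting action is free, the tracial states of the crossed product correspond to its invariant probability measures.
\end{proof}

\begin{remark}
The hypotheses on $(X,T)$ cannot be much relaxed. A minimal homeomorphism of $M$ has no periodic points, so $T$ must have none. On the other hand, an aperiodic homeomorphism of a finite-dimensional compact metric space has a zero-dimensional extension which is one-to-one over a set of full measure for all invariant measures \cite{Kul}. Thus, up to isomorphisms as in Theorem~\ref{main}, the minimal homeomorphisms of $M$ are exactly the aperiodic homeomorphisms of finite-dimensional compact metric spaces.
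\end{remark}

\section{Outlook}\label{outlook}

Our models are homeomorphisms, and the proof gives no control of derivatives. Some loss of regularity is unavoidable. A $C^2$ diffeomorphism of a surface with positive entropy has periodic points \cite{Kat}, and a Lipschitz homeomorphism of a closed manifold has finite entropy. For systems of finite entropy, can the model in Corollary~\ref{JK} be made Lipschitz, perhaps on a manifold of higher dimension?

We have also relied on a circle action, and among surfaces we have treated only the torus. Does Theorem~\ref{main} hold on every closed manifold of dimension at least two which admits a minimal homeomorphism? General position provides wandering trees in dimension three and above without any symmetry. What is missing is a substitute for the periodic maps.

\end{document}
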